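\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\HH}{\mathcal{H}^{d-1}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Si}{\mathrm{Si}}
\newcommand{\exc}{\mathfrak{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{Spectral edge detection and the Dirichlet--Jordan theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The most direct way to form an image from truncated spectral data is to sum its Fourier expansion over a ball of frequencies. For a function of bounded variation on the line, these sums converge to the mean of the one-sided limits, and their derivatives detect every jump. In three or more dimensions distant edges can focus, and the sums diverge even at the center of a uniform ball.

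In this paper, we show that the one-dimensional theory holds in every dimension $d$, for every bounded function of bounded variation, outside a set of zero $(d-1)$-dimensional Hausdorff measure. The result covers both Fourier integrals and Fourier series. It gives convergence on the edges themselves, the exact Gibbs profile, and the recovery of the position, normal and height of the jumps by filters with a sharp cutoff. No smoothness, curvature or separation of the edges is assumed. The exceptional set is optimal, and boundedness cannot be dropped when $d\ge4$.
\end{abstract}

\section{Introduction}

Let $f$ be an image, by which we mean a bounded real function on $\RR^d$ or on the torus, and suppose that $\hat f(\xi)$ has been measured for $|\xi|\le R$. These data are equivalent to the spherical partial sum $S_Rf$, the function obtained by setting the missing frequencies to zero. Spectral edge detection asks how the discontinuities of $f$ can be read from $S_Rf$.

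For $d=1$ the answer is classical \cite{zygmund}. If $f$ has bounded variation, then at every point
\begin{equation}\label{eq:oneD}
S_Rf(x)\to\frac{f(x+)+f(x-)}{2},\qquad \frac{\pi}{R}(S_Rf)'(x)\to f(x+)-f(x-).
\end{equation}
The first limit is the Dirichlet--Jordan theorem. The second goes back to Fej\'er, and is the prototype of the concentration kernels of Gelb and Tadmor \cite{gelbtadmor}.

To see what changes in higher dimensions, take the unit ball $B\subset\RR^3$. At its center,
\[
S_R1_B(0)=\frac2\pi\int_0^R\Big(\frac{\sin r}{r}-\cos r\Big)dr=1-\frac2\pi\sin R+o(1).
\]
The function is constant near the origin, but the ringing from the boundary focuses there and is comparable in size to the jump. This is Pinsky's phenomenon \cite{pinsky}. It grows like $R^{(d-3)/2}$ in dimension $d$. For Fourier series with $d\ge5$, the partial sums of a ball diverge on a dense set \cite{kuratsubo}.

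Greengard and Stucchio \cite{gs} proposed to extract the \emph{wavefront} of an image, that is, its edge points together with their normals, by applying directional filters to the data. They proved that this works for planar images whose edges are smooth, separated and of nonvanishing curvature. They left more general images open, and pointed to Pinsky's example as a reason to doubt that radial concentration methods converge without further smoothing. Algebraic methods reach high orders of accuracy \cite{batenkov,lyb}, but they require smooth edges as well.

The natural class for \eqref{eq:oneD} is that of functions of bounded variation, and the natural measure is the Hausdorff measure $\HH$, since a set of edges has zero volume. For piecewise smooth functions, convergence and the Gibbs phenomenon are analyzed in \cite{brandolinicolzani,colzanivignati,pinskytaylor}. Colzani \cite{colzani} proved an analogue of the Dirichlet--Jordan theorem for bounded variation in the plane. His method uses the size of the kernel, which for spherical sums is sufficient only when $d<3$. In higher dimensions one can use the fact that a bounded function of bounded variation lies in the Sobolev space $H^s$ for all $s<1/2$. This gives convergence almost everywhere \cite{carberysoria}, and capacity estimates such as those of \cite{montini} bound the dimension of the divergence set by $d-1$. Such a bound does not exclude divergence at every edge point.

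Here we prove that both limits in \eqref{eq:oneD} hold $\HH$-almost everywhere, in every dimension, for every bounded function of bounded variation. To our knowledge this is new for all $d\ge3$, even for indicator functions of sets of finite perimeter. In particular, a concentration method with a sharp radial cutoff does recover the wavefront. Focusing can spoil it only on a set that is negligible compared with an edge.

The proof borrows from several sources. We write partial sums in terms of waves, as in \cite{pinskytaylor}. We use a Fourier decay theorem for fractal measures \cite{lucarogers,mattila87}; estimates of this kind were applied to divergence sets in \cite{bbcr,csv}. We measure flatness by the excess, and use the Lipschitz approximation familiar from the theory of minimal surfaces \cite{maggi}. Our count of the scales that are not flat is in the spirit of quantitative differentiation \cite{ckn}. The new step is Proposition \ref{prop:one}, which controls focusing by the excess of an image in place of its energy.

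Section \ref{sec:form} contains the main theorem and an outline of the argument. The theorem is proved in section \ref{sec:asym} and applied to directional filters in section \ref{sec:filters}. Section \ref{sec:sharp} shows that it is optimal. The longer estimates are proved in two appendices.

\section{Mathematical Formulation}\label{sec:form}

Let $d\ge2$, and let $\XX$ be either $\RR^d$ or $\TT^d=\RR^d/\mathbb Z^d$. Functions on $\TT^d$ are regarded as periodic functions on $\RR^d$. We write $\hat f(\xi)=\int_\XX f(x)e^{-ix\cdot\xi}dx$, and denote by $m(D)$ the Fourier multiplier with symbol $m$. In the two cases,
\[
S_Rf(x)=\frac1{(2\pi)^d}\int_{|\xi|\le R}\hat f(\xi)e^{ix\cdot\xi}d\xi,
\qquad
S_Rf(x)=\sum_{\xi\in2\pi\mathbb Z^d,\ |\xi|\le R}\hat f(\xi)e^{ix\cdot\xi}.
\]
Constants $C$ and $c$ depend only on $d$ and on cutoff functions fixed once and for all. We set $t_+=\max(t,0)$.

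\subsection{The image class}

\begin{assumption}\label{ass:bv}
The image $f\in L^1(\XX)$ is real and satisfies $|f|\le1$. Its distributional gradient is a finite measure, whose total variation we denote by $\TV(f)$.
\end{assumption}

The bound $1$ is only a normalization. Edges may cross, touch, accumulate or have corners, and their contrast may tend to zero.

By the Federer--Vol'pert theorem \cite[Theorem 3.78]{afp}, for $\HH$-almost every $x$ there are numbers $f^\pm(x)$ and a unit vector $\nu(x)$ such that, as $r\to0$,
\begin{equation}\label{eq:blowup}
f(x+ry)\to f^+(x)1_{\{y\cdot\nu(x)>0\}}+f^-(x)1_{\{y\cdot\nu(x)<0\}}\quad\text{in }L^1_{\rm loc}(dy).
\end{equation}
We write $\bar f=(f^++f^-)/2$ and $[f]=f^+-f^-$. Where $[f]=0$, the vector $\nu$ is arbitrary. The pairs $(x,\pm\nu(x))$ with $[f](x)\ne0$ are the \emph{surfels} of $f$. For the images of \cite{gs}, they make up the wavefront.

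\begin{definition}
A Borel measure $\sigma$ on $\XX$ is \emph{admissible} if every closed ball of radius $r$ has measure at most $r^{d-1}$.
\end{definition}

By Frostman's lemma \cite[Theorem 8.8]{mattila95}, a Borel set that is null for every admissible measure is null for $\HH$.

\subsection{The main result}

Let $\Si(t)=\int_0^t r^{-1}\sin r\,dr$.

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass:bv} holds, with $\XX=\RR^d$ or $\TT^d$.
\begin{enumerate}
\item[(a)] For $\HH$-almost every $x$,
\begin{equation}\label{eq:gibbs}
\lim_{R\to\infty}S_Rf\Big(x+\frac yR\Big)=\bar f(x)+\frac{[f](x)}{\pi}\,\Si\big(y\cdot\nu(x)\big)
\end{equation}
locally uniformly in $y\in\RR^d$, and
\begin{equation}\label{eq:poly}
\sup_{R\ge2}\ \sup_{y\in\RR^d}\ (1+|y|)^{-d-1}\,|S_Rf(x+y/R)|<\infty .
\end{equation}
In particular $S_Rf(x)\to\bar f(x)$.
\item[(b)] For every admissible measure $\sigma$,
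\[
\int\Big(\sup_{R\ge2}|S_Rf|-C\Big)_+^2\,d\sigma\le C\,\TV(f).
\]
\end{enumerate}
\end{theorem}

Thus the overshoot of about nine percent, familiar from one dimension, occurs at almost every edge point of every such image. Part (b) limits the size of the set on which large spurious peaks can occur, at all cutoffs simultaneously.

\subsection{Informal description of the proof}

The argument has three steps.
\begin{enumerate}
\item We write $S_Rf(x)$ as an integral over waves emitted by $f$. Waves that have traveled a bounded number of wavelengths see only the limit \eqref{eq:blowup}, and they produce the right side of \eqref{eq:gibbs}.
\item Waves that have traveled $L$ wavelengths cannot concentrate well on an admissible measure. This gains a power of $L$ relative to their energy. It is not enough, because an edge contributes the same normalized energy to each of infinitely many octaves.
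\item A flat edge emits a single thin pulse and does not focus. We show that the gain persists when the energy is replaced by the deviation from flatness. That deviation is summable over the octaves.
\end{enumerate}

\section{Large $R$ Asymptotics of $S_Rf$}\label{sec:asym}

Throughout, $\kappa=1/d^2$ and $\epsilon=\kappa/12$.

\subsection{Partial sums as waves}

Fix radial functions $\Phi,P\in C_c^\infty(\RR^d)$, supported in $\{|\xi|\le1\}$ and $\{1/2\le|\xi|\le3\}$ respectively, with $\Phi+P=1$ for $|\xi|\le2$. Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The function
\begin{equation}\label{eq:h}
h_{R,T}(\tau)=\int\chi(s/T)\frac{\sin Rs}{\pi s}e^{is\tau}ds=\frac{T}{2\pi}\int_{-R}^R\hat\chi\big(T(\tau-t)\big)dt
\end{equation}
is the indicator of $[-R,R]$ smoothed at scale $1/T$.

Write $R=2^j\rho$, with $j\ge1$ an integer and $1\le\rho<2$. Let $n\ge1$ be an integer, with $n\le j$ if $\XX=\TT^d$. Then
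\begin{equation}\label{eq:split}
S_Rf=\Theta_{\rho,n}(2^{-j}D)f+\mathcal E_{R,n},
\end{equation}
where
\[
\Theta_{\rho,n}(\xi)=\Phi(\xi)+h_{\rho,2^n}(|\xi|)P(\xi),\qquad
\mathcal E_{R,n}=\big(1_{[0,R]}-h_{R,2^{n-j}}\big)(|D|)\,P(2^{-j}D)f .
\]
For $l\ge1$, the mean amplitude of the waves over a travel time of $2^l$ wavelengths is
\[
a_{j,l}(x)=\frac1r\int_{-2r}^{2r}\big|e^{is|D|}P(2^{-j}D)f(x)\big|\,ds,\qquad r=2^{l-j}.
\]
On $\TT^d$ we use this definition only for $l\le j$. We put $a_{j,l}=0$ for $l>j$, and collect the longer times in
\[
b_j=\sup_{2^j\le R<2^{j+1}}|\mathcal E_{R,j}| .
\]
On $\RR^d$ we put $b_j=0$. In both cases,
\begin{equation}\label{eq:tail}
|\mathcal E_{R,n}|\le\sum_{l\ge n}a_{j,l}+b_j .
\end{equation}
To see this, apply the first formula in \eqref{eq:h} to $h_{R,T}-h_{R,2^{n-j}}$. The integrand vanishes for $|s|\le2^{n-j}$ and is at most $1/|s|$ elsewhere. On $\TT^d$ take $T=1$. On $\RR^d$ let $T\to\infty$ and use dominated convergence in $\xi$.

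\subsection{Focusing at a single scale}

We take the wavelength as the unit of length. Let $\tilde P(\xi)=e^{|\xi|^2}P(\xi)$, and for a bounded function $g$ on $\RR^d$ set
\[
A_Lg(x)=\frac1L\int_{-2L}^{2L}\big|e^{is|D|}\tilde P(D)g(x)\big|\,ds .
\]

\begin{proposition}\label{prop:one}
There are constants $C_0,C_1,C$ with the following property. Let $L\ge2$, let $g$ be smooth and real with $|g|\le1$, and let $\nu$ be a unit vector. Define the excess
\[
\exc=\int_{|x|<C_0L}\big(|\nabla g|-\nu\cdot\nabla g\big)\,dx .
\]
Then every admissible measure $\sigma$ supported in $\{|x|\le\sqrt d\,L\}$ satisfies
\begin{equation}\label{eq:one}
\int\big(A_Lg-C_1L^{-1/2}\big)_+^2\,d\sigma\le CL^{-\epsilon}\,\exc .
\end{equation}
\end{proposition}

The proof is given in Appendix \ref{app:one}. The excess vanishes for a flat edge with normal $\nu$, and the term $C_1L^{-1/2}$ absorbs the pulse that such an edge emits. What matters in \eqref{eq:one} is that the right side is linear in $\exc$ and still gains a power of $L$.

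\subsection{Summing over the scales}

For $j\in\mathbb Z$ let $f_j=e^{4^{-j}\Delta}f$ and $M_j=\int_\XX|\nabla f_j|$. Convolution with a heat kernel does not increase total variation. Hence $M_j$ is nondecreasing and at most $\TV(f)$, and by telescoping
\begin{equation}\label{eq:telescope}
\sum_{j\ge1}(M_j-M_{j-l})\le l\,\TV(f).
\end{equation}

\begin{lemma}\label{lem:scales}
For all $j,l\ge1$ and every admissible $\sigma$,
\[
\int\big(a_{j,l}-C_12^{-l/2}\big)_+^2\,d\sigma\le C2^{-\epsilon l}(M_j-M_{j-l}).
\]
\end{lemma}

\begin{proof}
Let $r=2^{l-j}$; on the torus we may assume $r\le1$. We have $f_{j-l}=G*f_j$, where $G$ is the heat kernel of $\RR^d$ at a time between $3r^2/4$ and $r^2$. The function
\[
\delta=G*|\nabla f_j|-|G*\nabla f_j|
\]
is nonnegative, and its integral over $\XX$ is $M_j-M_{j-l}$.

Tile $\XX$ by half-open cubes $Q$ of side $r$. In each one choose a point $z$ with $r^d\delta(z)\le\int_Q\delta$, and a unit vector $\nu$ with $\nu\cdot(G*\nabla f_j)(z)=|G*\nabla f_j(z)|$. Then
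\[
\delta(z)=G*\big(|\nabla f_j|-\nu\cdot\nabla f_j\big)(z).
\]
The function being convolved is nonnegative, and $G\ge cr^{-d}$ on the ball of radius $C_0r$. Therefore
\begin{equation}\label{eq:cube}
\int_{|x-z|<C_0r}\big(|\nabla f_j|-\nu\cdot\nabla f_j\big)dx\le C\int_Q\delta .
\end{equation}

Put $g(y)=f_j(z+2^{-j}y)$ and $L=2^l$. Since $P(2^{-j}D)f=\tilde P(2^{-j}D)f_j$, we have $a_{j,l}(z+2^{-j}y)=A_Lg(y)$. In the variable $y$, the measure $2^{j(d-1)}\sigma|_Q$ is admissible and supported in $\{|y|\le\sqrt dL\}$. The excess of $g$ is $2^{j(d-1)}$ times the left side of \eqref{eq:cube}. Apply Proposition \ref{prop:one}, cancel the factor $2^{j(d-1)}$, and sum over $Q$.
\end{proof}

\subsection{What if the data lie on a lattice?}

On the torus a wave returns to its starting point, so that $b_j$ cannot be estimated locally. However, it involves only frequency shells of unit width, and for these the gain in step 2 is a power of the frequency. The following bound is proved in Appendix \ref{app:fractal}.

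\begin{lemma}\label{lem:lattice}
For every admissible $\sigma$ we have $\int b_j^2\,d\sigma\le C2^{-j\kappa/2}\,\TV(f)$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

Let $w(y)=c(1+|y|^2)^{-(d+1)/2}$ have integral one, and let $w_j(x)=2^{jd}w(2^jx)$. Define
\[
B_l^2=\sum_{j\ge1}\Big(w_j*\big(a_{j,l}-C_12^{-l/2}\big)_+\Big)^2,\qquad
B_0^2=\sum_{j\ge1}(w_j*b_j)^2 ,
\]
where $l\ge1$ in the first formula. Translates of admissible measures are admissible. Jensen's inequality, Lemmas \ref{lem:scales} and \ref{lem:lattice}, and \eqref{eq:telescope} thus give
\[
\int B_l^2\,d\sigma\le C\,l\,2^{-\epsilon l}\,\TV(f),\qquad \int B_0^2\,d\sigma\le C\,\TV(f).
\]
It follows that the Borel function $B=\sum_{l\ge0}B_l$ satisfies
\begin{equation}\label{eq:B}
\int B^2\,d\sigma\le C\,\TV(f)
\end{equation}
for every admissible $\sigma$. By Frostman's lemma, $B$ is finite $\HH$-almost everywhere.

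The spectrum of $\mathcal E_{R,n}$ lies in $\{|\xi|\le3\cdot2^j\}$. It is therefore reproduced by convolution with a fixed Schwartz function rescaled to width $2^{-j}$. Together with \eqref{eq:tail}, this yields
\begin{equation}\label{eq:error}
\begin{split}
(1+|y|)^{-d-1}|\mathcal E_{R,n}(x+2^{-j}y)|&\le C\,w_j*|\mathcal E_{R,n}|(x)\\
&\le C\Big(2^{-n/2}+\sum_{l\ge n}B_l(x)+w_j*b_j(x)\Big).
\end{split}
\end{equation}

For fixed $n$, the kernels of $\Theta_{\rho,n}(D)$, $1\le\rho\le2$, form a bounded set of Schwartz functions. With $n=1$, the first term in \eqref{eq:split} is thus bounded by a constant, and
\[
|S_Rf(x+2^{-j}y)|\le C(1+|y|)^{d+1}(1+B(x)).
\]
By \eqref{eq:B}, this proves (b) and \eqref{eq:poly}.

Now fix a point $x$ at which \eqref{eq:blowup} holds and $B(x)<\infty$, and restrict $y$ to a bounded set. For fixed $n$, \eqref{eq:blowup} and the boundedness of $f$ show that, as $j\to\infty$,
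\[
\big(\Theta_{\rho,n}(2^{-j}D)f\big)(x+2^{-j}y)\to\bar f(x)+\frac{[f](x)}{\pi}\int_0^\infty\Theta_{\rho,n}(\tau\nu)\frac{\sin(\tau\,y\cdot\nu)}{\tau}\,d\tau
\]
uniformly in $\rho$ and $y$. The right side is the result of applying $\Theta_{\rho,n}(D)$ to the step function in \eqref{eq:blowup}. By \eqref{eq:h},
\[
\int_0^\infty\big|\Theta_{\rho,n}(\tau\nu)-1_{[0,\rho]}(\tau)\big|\frac{d\tau}\tau\le C2^{-n},
\]
so the integral in the limit is within $C2^{-n}$ of $\Si(\rho\,y\cdot\nu)$.

Since $B(x)<\infty$, we have $w_j*b_j(x)\to0$ as $j\to\infty$, and $\sum_{l\ge n}B_l(x)\to0$ as $n\to\infty$. In \eqref{eq:split} and \eqref{eq:error}, let first $j$ and then $n$ tend to infinity. Replacing $y$ by $y/\rho$ gives \eqref{eq:gibbs}.\hfill$\Box$

\section{Directional Filters and Surfel Extraction}\label{sec:filters}

Theorem \ref{thm:main} determines the limit of every smooth filter applied to the truncated data. The filter need not vanish at the cutoff.

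\begin{corollary}\label{cor:filters}
Suppose that Assumption \ref{ass:bv} holds. There is an $\HH$-null set, depending only on $f$, outside of which
\begin{equation}\label{eq:filter}
\lim_{R\to\infty}m(D/R)S_Rf(x)=m(0)\bar f(x)+\frac{[f](x)}{2\pi i}\int_0^1\frac{m(\tau\nu)-m(-\tau\nu)}{\tau}\,d\tau
\end{equation}
for all $m\in C^\infty(\RR^d)$. Here $\nu=\nu(x)$. In particular,
\begin{equation}\label{eq:fejer}
\lim_{R\to\infty}\frac\pi R\,\nabla S_Rf(x)=[f](x)\,\nu(x).
\end{equation}
\end{corollary}

\begin{proof}
Only the values of $m$ on the unit ball matter, so we may take $m=\hat K$ with $K$ a Schwartz function. Then $m(D/R)S_Rf(x)=\int K(-y)S_Rf(x+y/R)\,dy$. By \eqref{eq:poly} we may pass to the limit \eqref{eq:gibbs} under the integral. Writing $\Si(t)=\int_0^1(e^{i\tau t}-e^{-i\tau t})\,d\tau/(2i\tau)$ gives \eqref{eq:filter}. The choices $m(\xi)=i\pi\xi_p$, $1\le p\le d$, give \eqref{eq:fejer}.
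\end{proof}

Formula \eqref{eq:fejer} extracts the surfels. Up to an $\HH$-null set, the limit is nonzero exactly on the edges. Its direction is the normal and its length is the contrast.

The corollary also covers filters of the type used in \cite{gs}, which retain a band $k_{\rm tex}<|\xi|\le k_{\max}$ and weight it by an angular window. Let $k_{\max}=R$ and $k_{\rm tex}=tR$, with $0<t<1$ fixed. Let $\mathcal W$ be smooth on $[t,1]$ and $\mathcal V$ smooth on the unit sphere. Choose a smooth $m$ equal to $\mathcal W(|\xi|)\mathcal V(\xi/|\xi|)$ for $t\le|\xi|\le1$. Applying \eqref{eq:filter} to $m$ at cutoff $R$ and to $m(t\,\cdot)$ at cutoff $tR$, we obtain
\[
m(D/R)(S_R-S_{tR})f(x)\to\frac{[f](x)}{2\pi i}\,\big(\mathcal V(\nu)-\mathcal V(-\nu)\big)\int_t^1\mathcal W(\tau)\frac{d\tau}{\tau}.
\]
A narrow window therefore responds, in the limit, only to the surfels whose normal line it meets.

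\section{The Result Is Optimal}\label{sec:sharp}

The two constructions below are of a standard kind. The first shows that no smaller class of exceptional sets is possible.

\begin{proposition}
Let $X\subset\XX$ be compact. There is a set $E$ of finite volume and finite perimeter such that $S_R1_E(x)$ diverges at every $x\in X$ if and only if $\HH(X)=0$.
\end{proposition}

\begin{proof}
Necessity follows from Theorem \ref{thm:main}. Suppose that $\HH(X)=0$. We choose open sets $U_0\supset U_1\supset\cdots\supset X$, where $U_n$ is a finite union of balls whose radii satisfy $\sum r^{d-1}\le2^{-n}$. Given $U_n$, take $0<t_n<2^{-n}$ so small that $e^{t_n\Delta}1_{U_n}\ge0.9$ on $X$. Then take the balls of $U_{n+1}$ so small that they lie in $U_n$ and $e^{t_n\Delta}1_{U_{n+1}}\le0.1$ everywhere.

Let $E=\bigcup_{n\text{ even}}(U_n\setminus U_{n+1})$. Then $1_E=\sum(-1)^n1_{U_n}$ almost everywhere, so $E$ has finite perimeter. On $X$, the function $e^{t_n\Delta}1_E$ is at least $0.8$ for even $n$ and at most $0.2$ for odd $n$. On the other hand,
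\[
e^{t\Delta}1_E(x)=\int_0^\infty2tRe^{-tR^2}S_R1_E(x)\,dR .
\]
If $S_R1_E(x)$ had a limit as $R\to\infty$, the left side would have a limit as $t\to0$.
\end{proof}

\begin{proposition}
If $d\ge4$, there is an unbounded $f\in W^{1,1}(\RR^d)$ such that $S_Rf(x)$ diverges at every $x$.
\end{proposition}

\begin{proof}
Let $\hat f(\xi)=(1+|\xi|^2)^{-(d-1)/4}$. This is the Bessel kernel of order $(d-1)/2>1$, which belongs to $W^{1,1}$ \cite[Chapter V]{stein}. Clearly $S_Rf(0)\to\infty$. For $x\ne0$, polar coordinates and the asymptotics of Bessel functions give
\[
\frac{d}{dR}S_Rf(x)=c\,|x|^{-(d-1)/2}\cos\Big(R|x|-\frac{(d-1)\pi}4\Big)+o(1),\qquad c>0 .
\]
Hence $S_Rf(x)$ fails the Cauchy criterion.
\end{proof}

\section{Conclusions}

For bounded images of bounded variation, spherical Fourier inversion behaves $\HH$-almost everywhere as it does on the line. The partial sums converge, they have the one-dimensional Gibbs profile, and filters with a sharp cutoff return the surfels. The reason is that focusing requires an edge to bend, and an image of finite total variation can bend appreciably at only a limited number of scales.

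Our statements concern exact data and the limit $R\to\infty$. They give no rate of convergence, and they do not address the assembly of surfels into surfaces, for which geometric hypotheses such as those of \cite{gs} remain relevant. We have also not decided whether boundedness is needed when $d=3$.

\appendix

\section{Waves on Admissible Measures}\label{app:fractal}

We use the following theorem on the average decay of Fourier transforms. It is the case of dimension $d-1$ of results of Mattila \cite{mattila87} for $d=2$, and of Luc\`a and Rogers \cite{lucarogers} for $d\ge3$.

\begin{theorem}\label{thm:decay}
Let $\beta<d-2+\frac1{d(d-1)}$. For every admissible measure $\mu$ supported in the unit ball of $\RR^d$, and every $\tau>1$,
\[
\int_{S^{d-1}}|\hat\mu(\tau\omega)|^2\,d\omega\le C_{d,\beta}\,\tau^{-\beta}\mu(\RR^d).
\]
\end{theorem}

Du and Zhang \cite{duzhang} improved the exponent, but all we need is that it exceeds $d-2$. For $\phi\in L^2(S^{d-1})$ write $U_\tau\phi(x)=\int e^{i\tau x\cdot\omega}\phi(\omega)\,d\omega$.

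\begin{lemma}\label{lem:sphere}
If $\sigma$ is admissible and supported in a ball of radius $\ell$ in $\RR^d$, then for all $\tau>0$,
\[
\int|U_\tau\phi|^2\,d\sigma\le C\ell^{d-1}(\tau\ell)^{-(d-2+\kappa)}\|\phi\|_2^2 .
\]
\end{lemma}

\begin{proof}
By translation and scaling we may assume that the ball is the unit ball and $\|\phi\|_2=1$. Then $|U_\tau\phi|\le C$ and $\sigma$ has mass at most one, which settles the case $\tau\le2$. Otherwise, fix $\beta>d-2+\kappa$ in the range of Theorem \ref{thm:decay}. For $Y=\{\mathrm{Re}\,U_\tau\phi>\lambda\}$, Fubini's theorem and the Cauchy--Schwarz inequality give
\[
\lambda\sigma(Y)\le\big\|\widehat{1_Y\sigma}(\tau\,\cdot)\big\|_{L^2(S^{d-1})}\le C\big(\tau^{-\beta}\sigma(Y)\big)^{1/2}.
\]
The same holds for $-\phi$ and $\pm i\phi$, so $\sigma\{|U_\tau\phi|>\lambda\}\le C\lambda^{-2}\tau^{-\beta}$. Integrating over $\tau^{-\beta/2}\le\lambda\le C$, we get $\int|U_\tau\phi|^2d\sigma\le C\tau^{-\beta}\log\tau$.
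\end{proof}

Write $x=(x',x_d)$ and $\xi=(\xi',\xi_d)$, and define
\[
Q_Lv(x)=\Big(\frac1L\int_{-2L}^{2L}|e^{is|D|}v(x)|^2ds\Big)^{1/2}.
\]

\begin{lemma}\label{lem:waves}
Let $\sigma$ be admissible and supported in $\{|x|\le\sqrt dL\}$. If $v\in L^2(\RR^d)$ has spectrum in $\{1/2\le|\xi|\le3\}$, then
\begin{equation}\label{eq:wide}
\int(Q_Lv)^2\,d\sigma\le CL^{-\kappa}\|v\|_2^2 .
\end{equation}
If the spectrum also lies in $\{|\xi'|\le2\vt\}$, where $L^{-1/2}\le\vt\le1/8$, then
\begin{equation}\label{eq:narrow}
\int(Q_Lv)^2\,d\sigma\le C\vt\,\|v\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_\tau(\omega)=\hat v(\tau\omega)$. Polar coordinates and Plancherel's theorem in $s$ give
\[
(Q_Lv(x))^2\le\frac CL\int_{1/2}^3|U_\tau\phi_\tau(x)|^2\,d\tau .
\]
Thus \eqref{eq:wide} follows from Lemma \ref{lem:sphere}.

For \eqref{eq:narrow}, by symmetry it is enough to show that $U=U_\tau\phi$ satisfies $\int|U|^2d\sigma\le C\vt L\|\phi\|_2^2$ when $\phi$ is supported in $\{|\omega'|\le4\vt,\ \omega_d>0\}$ and $1/2\le\tau\le3$. The spectrum of $U$ lies in the box $|\xi'|\le C\vt$, $|\xi_d-\tau|\le C\vt^2$. Consequently $|U|^2\le C\,|U|^2*W$, where
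\[
W(x)=\vt^{d+1}(1+\vt|x'|)^{-d-1}(1+\vt^2|x_d|)^{-4}.
\]
A box with $d-1$ sides $\vt^{-1}$ and one side $\vt^{-2}$ is covered by $C/\vt$ balls of radius $1/\vt$, so its measure is at most $C\vt^{-d}$. Summing over such boxes, and using $\vt^{-2}\le L$ and the support of $\sigma$, we find
\[
\sigma*W(x)\le C\vt\,(1+|x_d|/L)^{-2}.
\]
By Plancherel's theorem in $x'$, we have $\int|U(x',x_d)|^2dx'\le C\|\phi\|_2^2$ for each $x_d$. Hence $\int|U|^2d\sigma\le C\int|U|^2(\sigma*W)\,dx\le C\vt L\|\phi\|_2^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
We may assume $\XX=\TT^d$ and $j\ge2$, since otherwise $b_j=0$. Let $q\ge2$ be an integer, and let $v$ be a trigonometric polynomial with spectrum in $\{q\le|\xi|<q+1\}$. We claim that
\begin{equation}\label{eq:shell}
\int|v|^2d\sigma\le Cq^{1-\kappa}\|v\|_{L^2(\TT^d)}^2 .
\end{equation}
Lift $\sigma$ to $[0,1)^d$. Choose a Schwartz function $\varphi$ with $|\varphi|\ge1$ on this cube and with spectrum in the unit ball. Then $\varphi v$ has spectrum in $\{q-1\le|\xi|\le q+2\}$, and $\|\varphi v\|_{L^2(\RR^d)}\le C\|v\|_{L^2(\TT^d)}$. With $\phi_\tau(\omega)=\widehat{\varphi v}(\tau\omega)$, polar coordinates and the Cauchy--Schwarz inequality give
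\[
|\varphi v|^2\le C\int_{q-1}^{q+2}\tau^{2d-2}|U_\tau\phi_\tau|^2d\tau .
\]
Lemma \ref{lem:sphere} now yields \eqref{eq:shell}.

Next we use the Rademacher--Menshov argument. Order the lattice points of the shell by their length, and let $\Sigma_q(x)$ be the largest modulus of an initial sum of the terms $\hat f(\xi)e^{ix\cdot\xi}$. There are at most $Cq^d$ terms, so each initial sum consists of at most $C\log q$ dyadic blocks. The blocks of a given length are disjoint. Applying \eqref{eq:shell} to every block gives
\[
\int\Sigma_q^2\,d\sigma\le C(\log q)^2q^{1-\kappa}\sum_{q\le|\xi|<q+1}|\hat f(\xi)|^2 .
\]

The radial symbol defining $\mathcal E_{R,j}$ is $1_{[0,R]}-h_{R,1}$ times the profile of $P(2^{-j}\cdot)$. By \eqref{eq:h}, its supremum and its variation on $[q,q+1)$ are at most $C(1+|q-R|)^{-2}$. Summation by parts therefore gives
\[
b_j^2\le C\sum_{2^{j-1}\le q\le3\cdot2^j}\Sigma_q^2 .
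\]
Finally, $\|f(\cdot+z)-f\|_2^2\le2|z|\,\TV(f)$. Averaging over $|z|\le2^{-j}$ shows that $\sum_{|\xi|\ge2^{j-1}}|\hat f(\xi)|^2\le C2^{-j}\TV(f)$. Thus $\int b_j^2d\sigma\le Cj^22^{-j\kappa}\TV(f)$.
\end{proof}

\section{Proof of Proposition \ref{prop:one}}\label{app:one}

After a rotation, $\nu$ is the last coordinate vector. We may assume that $L$ is large, because for bounded $L$ the function $A_Lg$ is bounded and we can increase $C_1$.

\subsection{Reduction to sets}

Let $E$ be an open set with smooth boundary and inner unit normal $\nn=(\nn',\nn_d)$. Its gradient and its excess are the measures
\[
\nabla1_E=\nn\,\HH|_{\partial E},\qquad e=(1-\nn_d)\,\HH|_{\partial E}.
\]
Note that $|\nn'|^2\le2(1-\nn_d)$. It suffices to prove \eqref{eq:one} with $g$ replaced by $1_E$, with $\exc=e(\{|x|<C_0L\})$, and with $C_1/2$ in place of $C_1$.

Indeed, $g=-1+\int_{-1}^11_{E_t}dt$, where $E_t=\{g>t\}$ has smooth boundary for almost every $t$ by Sard's theorem. Since $\tilde P(0)=0$,
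\[
\big(A_Lg-C_1L^{-1/2}\big)_+\le\int_{-1}^1\big(A_L1_{E_t}-\tfrac12C_1L^{-1/2}\big)_+dt .
\]
By the coarea formula, the excesses of the sets $E_t$ integrate to the excess of $g$. The Cauchy--Schwarz inequality in $t$ completes the reduction.

Let $\ell=(\sqrt d+5)L$ and $Z=(-\ell,\ell)^d$. Choose $C_0$ so that the ball of radius $C_0L$ contains the cylinder $\{|x'|\le10d\ell,\ |x_d|\le\ell\}$. Take $\zeta\in C_c^\infty(Z)$ with $0\le\zeta\le1$ and $|\nabla\zeta|\le C$, equal to one for $|x|\le(\sqrt d+4)L$. Set
\[
\mu_p=\zeta\,\partial_p1_E,\qquad 1\le p\le d .
\]
Fix a Schwartz function $\psi$ with $\hat\psi=1$ for $|\xi|\le3$. Then $|\psi|\le Cw$, where $w$ is the weight of section \ref{sec:asym}. Integration by parts shows that
\begin{equation}\label{eq:bounded}
|\psi*\mu_p|+|w*\mu_p|\le C .
\end{equation}

\subsection{Two consequences of small excess}

The first lemma says that the excess controls the energy of the transverse derivatives.

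\begin{lemma}\label{lem:energy}
For $p<d$ we have $\|\psi*\mu_p\|_2^2\le C\exc$.
\end{lemma}

\begin{proof}
Let $Y=w*(\zeta e)$, so that $\int Y\le\exc$. We have $\zeta\HH|_{\partial E}=\zeta e+\mu_d$. The Cauchy--Schwarz inequality and \eqref{eq:bounded} give
\[
|\psi*\mu_p|^2\le CY\,(Y+w*\mu_d)\le CY(Y+1).
\]
Since $|\psi*\mu_p|^2\le C$ as well, it follows that $|\psi*\mu_p|^2\le CY$.
\end{proof}

The second is a version of the Lipschitz approximation theorem.

\begin{lemma}\label{lem:graph}
Let $0<\eta\le1$. There are a $C\eta$-Lipschitz function $\gamma:\RR^{d-1}\to\RR$ and a decomposition $\mu_d=F_1+F_2$ with the following properties. The measure $F_1$ is the image, under $x'\mapsto(x',\gamma(x'))$, of a density on $(-\ell,\ell)^{d-1}$ with values in $[0,1]$, and
\[
\|\psi*F_2\|_2^2\le C\eta^{-2}\exc .
\]
\end{lemma}

\begin{proof}
For almost every $x'$, the segment $\{x'\}\times(-\ell,\ell)$ meets $\partial E$ transversally at finitely many points. Moving upward, it enters $E$ at $c_+(x')$ points and leaves it at $c_-(x')$ points, with $|c_+-c_-|\le1$. The measure $\partial_d1_E$ is the integral over $x'$ of unit masses at the entries minus unit masses at the exits. By the area formula,
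\[
\int_{(-\ell,\ell)^{d-1}}c_-\,dx'=\int_{\partial E\cap Z}(-\nn_d)_+\,d\HH\le\exc/2 .
\]

Restrict $e$ to $\{|x'|<10d\ell,\ |x_d|<\ell\}$, and let $e'$ be its projection to $\RR^{d-1}$. Let $G_0$ be the set of $x'\in(-\ell,\ell)^{d-1}$ such that $e'(b)\le\eta^2|b|$ for every ball $b$ centered at $x'$. By the Hardy--Littlewood maximal theorem, the rest of $(-\ell,\ell)^{d-1}$ has measure at most $C\eta^{-2}\exc$.

Let $v(x')$ be the length of the part of the segment that lies in $E$. For a ball $b\subset\{|x'|<10d\ell\}$, put $\Gamma=\partial E\cap(b\times(-\ell,\ell))$. Then
\[
\HH(\Gamma)=e'(b)+\int_b(c_+-c_-)\,dx'\le e'(b)+|b| .
\]
If $b$ is centered in $G_0$, it follows that
\[
|\nabla v|(b)\le\int_\Gamma|\nn'|\,d\HH\le\big(2e'(b)\,\HH(\Gamma)\big)^{1/2}\le2\eta|b| .
\]
By Poincar\'e's inequality, the means of $v$ over concentric balls of radii $r$ and $r/2$ then differ by at most $C\eta r$. Summing over dyadic radii shows that $v$ is $C\eta$-Lipschitz on the set of its Lebesgue points in $G_0$. Let $\gamma$ be an extension of $\ell-v$ from this set, with the same Lipschitz constant.

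Let $G$ consist of those Lebesgue points in $G_0$ at which $c_+=1$ and $c_-=0$. Over $G$, the only crossing is at height $\gamma(x')$. Let $F_1$ be the restriction of $\mu_d$ to $G\times\RR$, and let $F_2=\mu_d-F_1$. Where $c_-\ge1$ we have $c_++c_-\le3c_-$. Where $c_-=0$ there is at most one crossing, and such a segment contributes to $F_2$ only if $x'\notin G_0$, up to a null set. So $F_2$ has total variation at most $C\eta^{-2}\exc$, and the same bound holds for $\|\psi*F_2\|_1$.

Finally, $|\psi*F_1|\le C\int(1+|y'|)^{-d-1}dy'\le C$. With \eqref{eq:bounded} this gives $|\psi*F_2|\le C$, and the $L^2$ estimate follows.
\end{proof}

\subsection{Decomposition into angles}

Let $\vt_0$ be the power of two with $L^{1/(2d)}\le\vt_0^2L<4L^{1/(2d)}$. For large $L$,
\[
L^{-1/2}\le\vt_0<L^{-\kappa/4}\le1/8 .
\]
A smooth dyadic partition in $\xi'$ gives $\tilde P=\sum_\vt P_\vt$, where $\vt$ runs over the powers of two in $[\vt_0,4]$. The piece $P_\vt$ is supported in $\{|\xi'|\le2\vt\}$, and also in $\{|\xi'|\ge\vt/2\}$ if $\vt>\vt_0$. Each derivative in $\xi'$ costs a factor $C/\vt$, and each derivative in $\xi_d$ costs a constant. Set
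\[
u_\vt(s,x)=e^{is|D|}P_\vt(D)1_E(x),\qquad \alpha_\vt(x)=\frac1L\int_{-2L}^{2L}|u_\vt(s,x)|\,ds ,
\]
so that $A_L1_E\le\sum_\vt\alpha_\vt$. From now on, $|x|\le\sqrt dL$ and $|s|\le2L$.

We first localize. Suppose that $m$ is supported in $\{1/2\le|\xi|\le3\}$, and that its derivatives of each order $N\ge0$ are $O(L^{(1+N)/2})$. For $|y|\ge4L$, the gradient of the phase $y\cdot\xi+s|\xi|$ has length at least $|y|/2$. Repeated integration by parts shows that the kernel of $e^{is|D|}m(D)$ and its gradient are $O(|y|^{-N})$ there, for every $N$. Moving the derivative $\partial_p$ off $1_E$, we obtain
\begin{equation}\label{eq:local}
e^{is|D|}m(D)\,\partial_p1_E(x)=e^{is|D|}m(D)\mu_p(x)+O(L^{-1}).
\end{equation}
We use this in two ways.

\medskip\noindent\emph{Transverse derivatives.} For $\vt>\vt_0$ we have $P_\vt=\sum_{p<d}i\xi_p\,m_{\vt,p}$, where $m_{\vt,p}=-i\xi_pP_\vt/|\xi'|^2$ is bounded by $C/\vt$. Let $v_\vt=\sum_{p<d}m_{\vt,p}(D)\mu_p$. By \eqref{eq:local} and Lemma \ref{lem:energy},
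\begin{equation}\label{eq:first}
u_\vt=e^{is|D|}v_\vt+O(L^{-1}),\qquad\|v_\vt\|_2^2\le C\vt^{-2}\exc .
\end{equation}

\medskip\noindent\emph{The normal derivative.} For $\vt<L^{-\kappa/4}$ we have $|\xi_d|\ge1/4$ on the support of $P_\vt$. Let $m_\vt=P_\vt/(i\xi_d)$, and let $K_s$ be the kernel of $e^{is|D|}m_\vt(D)$. Apply Lemma \ref{lem:graph} with $\eta=\vt^{1/3}$, and put $\tilde v_\vt=m_\vt(D)F_2$. By \eqref{eq:local},
\begin{equation}\label{eq:second}
u_\vt=K_s*F_1+e^{is|D|}\tilde v_\vt+O(L^{-1}),\qquad\|\tilde v_\vt\|_2^2\le C\vt^{-2/3}\exc .
\end{equation}

\begin{lemma}\label{lem:kernel}
We have $|K_s|\le C\vt^{d-1}$. Moreover, $|K_s(y)|\le CL^{-d}$ unless
\begin{equation}\label{eq:tube}
|y'|\le C\vt L\quad\text{and}\quad\big||y_d|-|s|\big|\le C\vt^2L .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from the volume of the support of $m_\vt$. For the second, treat the parts $\pm\xi_d>0$ separately and substitute $\xi'=\vt\omega$. The phase becomes
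\[
\vt\,y'\cdot\omega+(y_d\pm s)\xi_d+s\vt^2\frac{|\omega|^2}{|\xi|+|\xi_d|}.
\]
The amplitude and the last fraction have bounded derivatives of all orders in $(\omega,\xi_d)$. If \eqref{eq:tube} fails, with $C$ large, the linear part of the phase dominates and its gradient exceeds $\vt^2L$. Each integration by parts then gains a factor $C(\vt^2L)^{-1}\le CL^{-1/(2d)}$.
\end{proof}

The mass of $F_1$ is at most $CL^{d-1}$. The part of the kernel outside \eqref{eq:tube} therefore contributes $O(L^{-1})$ to $K_s*F_1$.

\subsection{Putting it together}

We show that
\begin{equation}\label{eq:goal}
\alpha_\vt\le\alpha_\vt^*+CL^{-1}\quad(\vt>\vt_0),\qquad \alpha_{\vt_0}\le\alpha_{\vt_0}^*+CL^{-1/2},
\end{equation}
with functions $\alpha_\vt^*\ge0$ that are small in $L^2(\sigma)$. There are three ranges.

\medskip\noindent\emph{Wide angles, $\vt\ge L^{-\kappa/4}$.} By \eqref{eq:first} we may take $\alpha_\vt^*=2Q_Lv_\vt$. By \eqref{eq:wide},
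\begin{equation}\label{eq:est1}
\|\alpha_\vt^*\|_{L^2(\sigma)}^2\le CL^{-\kappa}\vt^{-2}\exc .
\end{equation}

\medskip\noindent\emph{Intermediate angles, $\vt_0<\vt<L^{-\kappa/4}$.} On the set $|y'-x'|\le C\vt L$, the function $\gamma(y')$ differs from $\gamma(x')$ by at most $C\vt^{4/3}L$. By Lemma \ref{lem:kernel}, we have $K_s*F_1(x)=O(L^{-1})$ unless $s$ belongs to
\[
I(x)=\Big\{s:\ \big||s|-|x_d-\gamma(x')|\big|\le C\vt^{4/3}L\Big\}.
\]
In other words, the pulse from the graph passes $x$ during a fraction $C\vt^{4/3}$ of the time. On $I(x)$ we use \eqref{eq:first} and the Cauchy--Schwarz inequality. Off $I(x)$ we use \eqref{eq:second}. This gives \eqref{eq:goal} with
\[
\alpha_\vt^*=C\vt^{2/3}Q_Lv_\vt+2Q_L\tilde v_\vt .
\]
By \eqref{eq:narrow},
\begin{equation}\label{eq:est2}
\|\alpha_\vt^*\|_{L^2(\sigma)}^2\le C\big(\vt^{4/3}\cdot\vt\cdot\vt^{-2}+\vt\cdot\vt^{-2/3}\big)\exc\le C\vt^{1/3}\exc .
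\end{equation}

\medskip\noindent\emph{The narrowest angle, $\vt=\vt_0$.} Here we bound $K_s*F_1$ pointwise, integrating first in $s$ and then in $y'$. Lemma \ref{lem:kernel} gives
\[
\frac1L\int_{-2L}^{2L}|K_s*F_1(x)|\,ds\le\frac CL\,\vt_0^{d-1}(\vt_0^2L)(\vt_0L)^{d-1}+\frac CL\le\frac CL(\vt_0^2L)^d\le CL^{-1/2}.
\]
By \eqref{eq:second} we may take $\alpha_{\vt_0}^*=2Q_L\tilde v_{\vt_0}$. By \eqref{eq:narrow}, this function also satisfies \eqref{eq:est2}.

\medskip
There are $O(\log L)$ angles, so \eqref{eq:goal} gives $A_L1_E\le CL^{-1/2}+\sum_\vt\alpha_\vt^*$. Summing the geometric series in \eqref{eq:est1} and \eqref{eq:est2}, we obtain
\[
\Big\|\sum_\vt\alpha_\vt^*\Big\|_{L^2(\sigma)}\le C\big(L^{-\kappa/4}+L^{-\kappa/24}\big)\exc^{1/2}.
\]
Since $\epsilon=\kappa/12$, this proves Proposition \ref{prop:one}.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{afp} L. Ambrosio, N. Fusco and D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

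\bibitem{bbcr} J. A. Barcel\'o, J. Bennett, A. Carbery and K. M. Rogers. On the dimension of divergence sets of dispersive equations. \emph{Math. Ann.}, 349, 2011.

\bibitem{batenkov} D. Batenkov. Complete algebraic reconstruction of piecewise-smooth functions from Fourier data. \emph{Math. Comp.}, 84, 2015.

\bibitem{brandolinicolzani} L. Brandolini and L. Colzani. Localization and convergence of eigenfunction expansions. \emph{J. Fourier Anal. Appl.}, 5, 1999.

\bibitem{carberysoria} A. Carbery and F. Soria. Almost-everywhere convergence of Fourier integrals for functions in Sobolev spaces, and an $L^2$-localisation principle. \emph{Rev. Mat. Iberoamericana}, 4, 1988.

\bibitem{csv} A. Carbery, F. Soria and A. Vargas. Localisation and weighted inequalities for spherical Fourier means. \emph{J. Anal. Math.}, 103, 2007.

\bibitem{ckn} J. Cheeger, B. Kleiner and A. Naor. Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$. \emph{Acta Math.}, 207, 2011.

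\bibitem{colzani} L. Colzani. Fourier expansions of functions with bounded variation of several variables. \emph{Trans. Amer. Math. Soc.}, 358, 2006.

\bibitem{colzanivignati} L. Colzani and M. Vignati. The Gibbs phenomenon for multiple Fourier integrals. \emph{J. Approx. Theory}, 80, 1995.

\bibitem{duzhang} X. Du and R. Zhang. Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions. \emph{Ann. of Math.}, 189, 2019.

\bibitem{gelbtadmor} A. Gelb and E. Tadmor. Detection of edges in spectral data. \emph{Appl. Comput. Harmon. Anal.}, 7, 1999.

\bibitem{gs} L. Greengard and C. Stucchio. Spectral edge detection in two dimensions using wavefronts. arXiv:0909.5453, 2009.

\bibitem{kuratsubo} S. Kuratsubo. On pointwise convergence of Fourier series of the indicator function of $N$ dimensional ball. \emph{J. Fourier Anal. Appl.}, 16, 2010.

\bibitem{lyb} M. Levinov, Y. Yomdin and D. Batenkov. Algebraic reconstruction of piecewise-smooth functions of two variables from Fourier data. arXiv:2503.02254, 2025.

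\bibitem{lucarogers} R. Luc\`a and K. M. Rogers. Average decay of the Fourier transform of measures with applications. \emph{J. Eur. Math. Soc.}, 21, 2019.

\bibitem{maggi} F. Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.

\bibitem{mattila87} P. Mattila. Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets. \emph{Mathematika}, 34, 1987.

\bibitem{mattila95} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{montini} E. Montini. On the capacity of sets of divergence associated with the spherical partial integral operator. \emph{Trans. Amer. Math. Soc.}, 355, 2003.

\bibitem{pinsky} M. A. Pinsky. Pointwise Fourier inversion and related eigenfunction expansions. \emph{Comm. Pure Appl. Math.}, 47, 1994.

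\bibitem{pinskytaylor} M. A. Pinsky and M. E. Taylor. Pointwise Fourier inversion: a wave equation approach. \emph{J. Fourier Anal. Appl.}, 3, 1997.

\bibitem{stein} E. M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{zygmund} A. Zygmund. \emph{Trigonometric Series}. Cambridge University Press, second edition, 1959.

\end{thebibliography}

\end{document}
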